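\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Nm}{\mathrm N}
\newcommand{\cond}{\operatorname{cond}}\newcommand{\La}{L^{\rm alg}}
\newcommand{\ve}{\varepsilon}\newcommand{\ov}{\overline}\newcommand{\wh}{\widehat}
\newcommand{\bx}{\mathbf x}\newcommand{\jj}{\mathrm j}
\newcommand{\CB}{\mathcal B}\newcommand{\CE}{\mathcal E}\newcommand{\CW}{\mathcal W}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
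\title{Hecke $L$-values, ring class towers and\\ effective mod $\ell$ non-vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda$ be a critical Hecke character over an imaginary quadratic field $K$, not necessarily self-dual. Let $\ell$ be a prime and $S$ a finite set of other primes. We give a formula for the $\ell$-adic valuation of the normalised value $L(1,\lambda\nu)$, valid for all but finitely many ring class characters $\nu$ unramified outside $S$. If $\ell$ splits in $K$, or if $\lambda$ is unramified at $\ell$ and has small weight, then the formula is explicit and holds as soon as the conductor of $\nu$ exceeds a fixed power of that of $\lambda$. This is optimal up to the exponent, and it yields mod $\ell$ non-vanishing in a sector of the two-variable family. At non-split $\ell$ a direct quantitative argument takes the place of Ratner's theorem.
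\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Washington \cite{Wa} proved that the Dirichlet $L$-values in a cyclotomic $\Z_p$-tower are eventually prime to a given prime $\ell\ne p$. Friedman \cite{Fr} extended this to towers ramified at several primes. Over an imaginary quadratic field $K$ one asks the same question for Hecke $L$-values twisted by ring class characters.

Hida \cite{Hi1} studied it through Eisenstein series when $\ell$ splits in $K$. Finis \cite{Fi} studied it through theta functions when the character is self-dual and $p$ splits. Burungale, He, Kobayashi and Ota \cite{BHKO} treated self-dual characters of infinity type $(1,0)$ at split and inert primes alike. They determined the $\ell$-adic valuation for all but finitely many characters of the anticyclotomic $\Z_p$-extension. Their proof uses Ratner's theorem and gives no bound for the exceptions.

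In this paper we bound the conductors of the exceptional twists by a power of the conductor of the character being twisted. We also allow the twists to ramify at several primes, and we drop self-duality, whether or not $\ell$ splits.

\subsection{Main results}
\subsubsection{Setting}
Let $-D_K$ be the discriminant of $K$ and $\eta$ its quadratic character. Write $O_K=\Z\theta+\Z$ with $\operatorname{Im}\theta<0$. Fix a prime $\ell$ and embeddings of $\ov\Q$ in $\C$ and $\C_\ell$, and normalise $v_\ell(\ell)=1$. Let $E$ be an elliptic curve over a number field, with good reduction at the chosen place above $\ell$ and with a N\'eron differential $\omega_E$ at that place whose period lattice is $\Omega_KO_K$. Let $\A$ be the ad\`eles of $\Q$, and $\A'$ the finite ad\`eles away from $\ell$.

Fix integers $k\ge1$ and $\kappa\ge0$. Let $\lambda$ be a Hecke character over $K$ with
\begin{equation}\label{type}
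\lambda_\infty(z)=z^{-1-\kappa}\,\ov z^{\,k+\kappa-1}.
\end{equation}
Infinity type $(1,0)$ is the case $(k,\kappa)=(1,0)$. Up to conjugation and the functional equation, every critical Hecke $L$-value over $K$ is such an $L(1,\lambda)$. Put
\[
\chi=\lambda|\cdot|_{\A_K},\qquad \omega=\lambda|_{\A^\times}|\cdot|_\A,\qquad N_\lambda=2\,\Nm(\cond\lambda),\qquad d=\inf_{x\in\A'^\times}v_\ell(\omega(x)-\eta(x)).
\]
The character $\lambda$ is \emph{self-dual} if $\omega=\eta$, that is if $d=\infty$. It then has a root number $\epsilon(\lambda)=\pm1$. It is \emph{residually self-dual} if $d>0$. The normalised $L$-value is
\[
\La(\lambda)=\frac{\Gamma(k+\kappa)}{\mathfrak g(\lambda)}\Big(\frac{2\pi}{\sqrt{D_K}}\Big)^{\kappa}\frac{L(1,\lambda)}{\Omega_K^{k+2\kappa}}\in\ov\Q .
\]
Here $\mathfrak g(\lambda)=1$, except when $\ell=\mathfrak l\ov{\mathfrak l}$ splits, with $\ov{\mathfrak l}$ the chosen place, and $\chi_{\mathfrak l}$ has conductor $\ell^n>1$. In that case $\mathfrak g(\lambda)=\sum_{u\in(\Z/\ell^n)^\times}\chi_{\mathfrak l}^{-1}(u/\ell^n)e^{2\pi iu/\ell^n}$.

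We call $\ell$ \emph{good} for $\lambda$ in each of the following cases:
\begin{itemize}
\item $\ell$ splits in $K$;
\item $\ell$ is inert in $K$, $\lambda$ is unramified at $\ell$, and $k+\kappa<\ell$;
\item $\ell$ ramifies in $K$, $\lambda$ is unramified at $\ell$, and $(k,\kappa)=(1,0)$.
\end{itemize}
Thus in infinity type $(1,0)$ every $\ell\nmid\Nm(\cond\lambda)$ is good, including $2$ and $3$.

Let $q$ be non-split in $K$, and let $\psi_q$ be the character $x\mapsto e^{2\pi ix}$ of $\Q_q/\Z_q$. For $y\in\Q_q^\times$ put
\[
W_q(y)=L(0,\chi_q)\int_{q^{-n}\Z_q}\chi_q^{-1}(\theta+x)\psi_q(xy)\,dx\qquad(n\gg0).
\]
For $q\ne\ell$ put $\mu_\ell(\lambda_q)=\inf_{x\in K_q^\times}v_\ell(\chi_q(x)-1)$ if $\lambda_q$ is ramified, and $\mu_\ell(\lambda_q)=0$ otherwise. With sums over the non-split primes $q\neq\ell$, define
\[
\mu_\ell(\lambda)=\sum_q\mu_\ell(\lambda_q),\qquad
\mu_\ell^\pm(\lambda)=\inf\Big\{\sum_qv_\ell(W_q(y_q)):\ y\in\A'^\times,\ \eta(y)=\pm1\Big\}.
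\]
Finally, put $\mu^*_\ell(\lambda)=\mu_\ell^+(\lambda)$ if $\ell\nmid D_K$, and $\mu_\ell^*(\lambda)=\mu_\ell(\lambda)$ if $\ell\mid D_K$.

\subsubsection{Effective non-vanishing}
Let $S$ be a finite set of primes with $\ell\notin S$. Let $\Xi_S$ be the group of finite order characters of $\A_K^\times/K^\times\A^\times$ unramified outside $S$.

\begin{thm}\label{thmA}
There is an effectively computable $A=A(K,\ell,S,k,\kappa)$ with the following property. Let $\lambda$ be as in \eqref{type}, and suppose that $\ell$ is good for $\lambda$. Then every $\nu\in\Xi_S$ with $\Nm(\cond\nu)\ge N_\lambda^A$ satisfies
\[
v_\ell(\La(\lambda\nu))=\mu^*_\ell(\lambda\nu).
\]
The right side equals $\mu_\ell(\lambda\nu)$ if $\lambda$ is not residually self-dual, or if $\lambda$ is self-dual and $\epsilon(\lambda\nu)=+1$. It always lies between $\mu_\ell(\lambda\nu)$ and $\mu_\ell(\lambda\nu)+d$.
\end{thm}

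In general the bound $N_\lambda^A$ cannot be replaced by $N_\lambda^{o(1)}$ (cf.~Proposition~\ref{sharp}). Since $A$ does not depend on $\lambda$, the theorem also applies to twists that are not anticyclotomic.

\begin{cor}\label{corB}
There is $A'=A'(K,\ell,S,k,\kappa)$ such that, if $\ell$ is good for $\lambda$, then $v_\ell(\La(\lambda\rho))=\mu_\ell^*(\lambda\rho)$ for every finite order Hecke character $\rho$ unramified outside $S$ with
\[
\Nm(\cond\rho)\ge\big(N_\lambda\cond(\rho|_{\A^\times})\big)^{A'}.
\]
\end{cor}

For the $\Z_p^2$-extension of $K$, this covers every product of a cyclotomic character of order $p^a$ and an anticyclotomic character of order $p^b$ in a sector $b\ge C(a+1)$.

\subsubsection{The remaining primes}
The next result has no hypothesis on the weight or on the ramification at $\ell$.

\begin{thm}\label{thmC}
Let $\ell$ be non-split in $K$. For $\lambda$ as in \eqref{type} there are $\tau^\pm(\lambda)\in\Q\cup\{\infty\}$, not both infinite and depending only on $\lambda_\infty$, $\lambda_\ell$ and $\omega$, such that
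\[
v_\ell(\La(\lambda\nu))=\min_\pm\big(\tau^\pm(\lambda\nu)+\mu_\ell^\pm(\lambda\nu)\big)
\]
for all but finitely many $\nu\in\Xi_S$. The right side equals $\min_\pm\tau^\pm(\lambda\nu)+\mu_\ell(\lambda\nu)$ if $\lambda$ is not residually self-dual, or if $\lambda$ is self-dual and $\epsilon(\lambda\nu)=+1$. It is finite if $\lambda$ is not self-dual.
\end{thm}

Note that $\nu_\ell=1$ if $\ell$ is inert, and that $\nu_\ell$ has at most two possibilities if $\ell$ ramifies.

\subsubsection{Relation to prior work}
Theorem 1.1 of \cite{BHKO} concerns self-dual $\lambda$ of infinity type $(1,0)$ and $S=\{p\}$. It assumes that $\ell$ and $p$ are prime to $N_\lambda$, and that $\ell\ge5$ if $\epsilon(\lambda)=-1$. Theorem~\ref{thmA} contains it. The invariant of \cite{BHKO} is defined with units in place of $K_q^\times$ and with inert $q$ only, but it agrees with ours in that setting. Indeed, ramified $q$ contribute nothing. For inert $q$ we have $\chi_q(q)=-1/q$, and a positive contribution of the units is at most $1$ and forces $\ell\mid q+1$. Burungale, He, Tian and Ye \cite{BHTY} extended the method of \cite{BHKO} to self-dual characters of CM fields at ordinary $\ell$.

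Characters that are not self-dual were studied for split $\ell$ by Hida \cite{Hi1}, Hsieh \cite{Hs} and He \cite{He}. The density theorem behind these works had a gap \cite{Hi2}, which Ohta \cite{Oh} has filled for modular curves. So for split $\ell$ and a single prime $p$, the essential novelty here is the bound. For $\ell$ and $p$ both split, Kundu and Lei \cite{KL} study Zariski dense sets of characters of the $\Z_p^2$-extension, and Tanaka \cite{Ta} treats the $\Z_p$-extension ramified at one prime above $p$. As far as we know, these works give no bound for the exceptional twists, do not treat several primes at once, and do not go beyond self-dual characters at non-split $\ell$.

\subsection{Strategy}
\subsubsection{Galois averages}
We write $\La(\lambda\nu)$ as a sum of CM values of an Eisenstein series and average over the conjugates of $\nu$. This device comes from Sinnott \cite{Si}, Vatsal \cite{Va} and Hida \cite{Hi1}. It leaves a sum of boundedly many terms, and we must show that these are linearly independent modulo $\ell$ as functions on a torus orbit. The formula for the valuation then comes from Fourier coefficients.

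\subsubsection{Split primes}
Here we intersect subvarieties of a product of modular curves with their Hecke translates, following Edixhoven \cite{Ed} and Edixhoven--Richard \cite{ER}. A recurrence argument in the ring class group keeps all degrees polynomially bounded.

\subsubsection{Non-split primes}
Here the CM points reduce to a definite Shimura set, where independence is usually deduced from Ratner's theorem (cf.~\cite{CV}). Linear independence needs much less than equidistribution. Our function is an eigenvector for a compact group of unipotent elements. Hence a single transverse displacement in the unipotent direction turns a linear relation into a shorter one. We produce such a displacement in polynomial time. The tools are versions of the polynomial divergence of Ratner \cite{Ra}, the linearisation of Dani--Margulis \cite{DM} and the closing lemma of Lindenstrauss--Mohammadi \cite{LM}. We prove the versions that we need.

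\subsection{Organisation}
Section~\ref{s2} introduces the Eisenstein series and finds the least valuation of its CM values. Section~\ref{s3} treats the Galois average. Section~\ref{s4} proves the independence, and Section~\ref{s5} deduces the main results.

\subsection{Vistas}
Three problems remain open. We do not evaluate $\tau^\pm$, or obtain a bound uniform in $\lambda$, when $\ell$ is not good. We have not optimised $A$. Most importantly, we do not reach the whole two-variable family, and in particular we say nothing about the cyclotomic line.

\subsection{Notation}
We write $v=v_\ell$, and the words \emph{unit} and \emph{integral}, applied to values of functions, refer to $v$. Put $O_q=O_K\otimes\Z_q$ and $\psi=\prod\psi_q$. Haar measures give $\Z_q$, $\Z_q^\times$ and $O_q^\times$ volume one. Put
\[
G=\GL_2(\A'),\quad G^1=\SL_2(\A'),\quad G^\pm=\{g\in G:\eta(\det g)=\pm1\},\quad u(x)=\mat1x01,\quad a(y)=\mat y001 .
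\]
Identify $m\theta+n\in K$ with the row vector $(m,n)$. This embeds $\T=(K\otimes\A')^\times$ in $G$. The character $\chi$ has unit values on $\T$. Matrices act on functions by $(g\phi)(x)=\phi(xg)$. Implied constants are effective and depend only on $K,\ell,S,k,\kappa$.

\section{Eisenstein series and CM points}\label{s2}
This section attaches to $\lambda$ functions on a Hecke orbit of CM points and determines their least valuations (cf.~Propositions~\ref{good} and~\ref{bad}).

\subsection{Local test functions}
Let $\mathcal S_q$ be the space of $\ov\Q$-valued Schwartz functions $\phi$ on $K_q=\Q_q^2$ with $z\phi=\omega(z)^{-1}\phi$ for $z\in\Z_q^\times$. Put
\[
\tilde\phi(m,m')=\int_{\Q_q}\phi(m,n)\psi(m'n)\,dn,\qquad W(\phi,y)=\int_{\Q_q^\times}\tilde\phi(m,y/m)\,\omega(m)\,d^\times m .
\]
These are finite sums, and for $q\ne\ell$ they are integral if $\phi$ is. For $x\in\Q_q$ and $y',z\in\Q_q^\times$,
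\begin{equation}\label{Wrule}
\begin{gathered}
W(u(x)\phi,y)=\psi(-xy)W(\phi,y),\qquad W(a(y')\phi,y)=\omega(y')^{-1}W(\phi,yy'),\\
W(z\phi,y)=\chi(z)^{-1}W(\phi,y).
\end{gathered}
\end{equation}

For a finite place $w$ of $K$, put $\Phi_w=1_{O_w}$ if $\chi_w$ is unramified and $\Phi_w=\chi_w^{-1}1_{O_w^\times}$ otherwise. There is one exception. If $\ell$ splits and $\chi_{\mathfrak l}$ has conductor $\ell^n>1$, put $\Phi_{\mathfrak l}=\mathfrak g(\lambda)^{-1}\chi_{\mathfrak l}^{-1}1_{\ell^{-n}\Z_\ell^\times}$, whose Fourier transform is $\chi_{\mathfrak l}1_{\Z_\ell^\times}$. Let $\Phi_q=\bigotimes_{w\mid q}\Phi_w$. If $q\mid D_K$, fix a uniformiser $\varpi_q$ of $K_q$ and put $\phi^\flat=\phi+\chi(\varpi_q)\varpi_q\phi$. Otherwise put $\phi^\flat=\phi$.

If $q=w\ov w$ splits, choose $h_q\in\SL_2(\Z_q)$ such that $(h_q\Phi_q)(m,n)$ is a unit multiple of $\Phi_{\ov w}(m)\Phi_w(n)$. We take $w=\mathfrak l$ if $q=\ell$, and $h_q=1$ if $q\neq\ell$ and $\chi_q$ is unramified.

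For $q\ne\ell$ and $s\ge3$, put
\[
\Psi_{q,s}(m,n)=\omega(m)^{-1}\psi(-n/m)\,1_{\Z_q^\times}(m)\,1_{q^{-s}\Z_q}(n).
\]
Then $\tilde\Psi_{q,s}(m,m')$ equals $q^s\omega(m)^{-1}$ if $m\in\Z_q^\times$ and $mm'\in1+q^s\Z_q$, and vanishes otherwise. Hence
\begin{equation}\label{Psi}
W(\Psi_{q,s},\cdot)=q^s1_{1+q^s\Z_q},\qquad u(x)\Psi_{q,s}=\psi(-x)\Psi_{q,s}\quad(x\in q^{-s}\Z_q).
\end{equation}

The next two lemmas are close to local calculations of Hsieh \cite{Hs} and He \cite{He}.

\begin{lem}\label{loc}
\begin{itemize}
\item[(a)] If $q$ is non-split, then $W(\Phi_q^\flat,\cdot)=W_q\ne0$. If also $q\ne\ell$, then $\inf_yv(W_q(y))=\mu_\ell(\lambda_q)$.
\item[(b)] If $q\ne\ell$ splits, then $\inf_yv(W(h_q\Phi_q,y))=0$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Suppose that $t\phi=\chi(t)^{-1}\phi$ for $t\in O_q^\times$, and put $Z(\phi)=\int_{K_q^\times}\phi\chi$. Substituting $n=mx$ gives
\begin{equation}\label{toric}
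W(\phi^\flat,y)=\lim_{i\to\infty}\int_{q^{-i}\Z_q}\psi(xy)\int_{\Q_q^\times}\phi^\flat(m(\theta+x))\chi(m)\,d^\times m\,dx=\frac{Z(\phi)}{L(0,\chi_q)}W_q(y).
\end{equation}
The integrals may be interchanged because, for small $|m|$, the integral over $x$ vanishes for all large $i$. The same holds with any element of odd valuation in place of $\varpi_q$. As $Z(\Phi_q)=L(0,\chi_q)$, the first identity follows.

By Fourier inversion, $W_q$ vanishes on $\Q_q^\times$ if and only if $\chi_q(\theta+x)$ is constant in $x$. Since $\chi_q(\theta+x)=\chi_q(x)$ for large $|x|$, this means that $\chi_q=1$. That is excluded, as $|\chi_q|=|\cdot|_{K_q}^{k/2}$. If $q\ne\ell$ and $\chi_q$ is ramified, the same equivalences hold modulo any ideal of $\ov\Z_\ell$, and they give the infimum. If $\chi_q$ is unramified and $q$ is inert, then
\begin{equation}\label{sph}
W_q(y)=W(1_{O_q},y)=\sum_{0\le i\le v_q(y)}\omega_q(q)^i ,
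\end{equation}
which is $1$ on $\Z_q^\times$. If $\chi_q$ is unramified and $q\mid D_K$, then $\tilde1_{\varpi_q^{-1}O_q}$ has support $q^{-1}\Z_q\times\Z_q$ and its values there are roots of unity. So for $q\neq\ell$ the value $W_q(q^{-1})$ is a unit.

(b) The partial Fourier transform of $h_q\Phi_q$ is a product of two functions of one variable, each with unit values on its support. For $y$ of the least possible valuation, $W(h_q\Phi_q,y)$ has a single term.
\end{proof}

\subsection{Signs}
Put $\hat\phi(m,n)=\iint\phi(m',n')\psi(mn'-m'n)\,dm'dn'$. This transform interchanges the two variables of $\tilde\phi$. It satisfies $\wh{g\phi}=|\det g|^{-1}g'\hat\phi$, where $g'$ is the matrix $g/\det g$. In particular,
\begin{equation}\label{FE}
W(\hat\phi,y)=\eta_q(y)W(\phi,y)\qquad\text{if }\omega_q=\eta_q.
\end{equation}

\begin{lem}\label{sign}
\begin{itemize}
\item[(a)] Every inert $q\ne\ell$ has $v(1+\omega_q(q))\ge d$, with equality for infinitely many $q$. Hence $\min_\pm\mu_\ell^\pm(\lambda)=\mu_\ell(\lambda)$ and $\mu_\ell^{\mp}(\lambda)\le\mu_\ell^\pm(\lambda)+d$.
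\item[(b)] If $\lambda$ is self-dual, then $\epsilon(\lambda)=\prod_{q<\infty}\epsilon_q$ for signs $\epsilon_q$ with the following properties. If $q$ splits or $\chi_q$ is unramified, then $\epsilon_q=1$. If $q$ is non-split, then $W_q(y)=0$ unless $\eta_q(y)=\epsilon_q$.
\item[(c)] If $q\neq\ell$, $g\in\GL_2(\Q_q)$ and $\eta_q(y\det g)=-1$, then $v(W(g\Psi_{q,s},y))\ge d$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The inequality is clear, so assume $d<\infty$. The character $\omega\eta$ of $\A'^\times$ extends to a continuous $\ell$-adic character of $\A_f^\times/\Q_{>0}^\times$. The elements $x$ with $v(\omega\eta(x)-1)>d$ form a proper open subgroup, which cannot contain the coset $\eta=-1$. Dirichlet's theorem gives the primes. By \eqref{sph}, multiplying $y$ by a uniformiser at a large such prime changes $\eta(y)$ and raises the valuation by $d$. The formula for the minimum is Lemma~\ref{loc}(a).

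(b) We have $\chi(\ov x)=\chi(x)^{-1}|x|_{\A_K}$. The function $x\mapsto\hat\phi(\ov x)$ is the Fourier transform of $\phi$ for the character $\psi(\operatorname{Tr}(x/(\ov\theta-\theta)))$. So Tate's local functional equation reads $Z(\hat\phi)=\epsilon_qZ(\phi)$, and $\epsilon(\lambda)$ is the product of these constants over all places. At infinity the character is $e^{-2\pi ix}$. The function $x^{2\kappa+1}e^{-2\pi x\ov x/\sqrt{D_K}}$ is its own transform, so $\epsilon_\infty=1$. At a split prime the two epsilon factors are mutually inverse. At an unramified $\chi_q$ we use $\hat1_{O_q}=1_{O_q}$.

For non-split $q$, the transform of $\Phi_q^\flat$ is $(\hat\Phi_q)^\flat$, formed with $\ov\varpi_q^{-1}$ in place of $\varpi_q$. Hence \eqref{toric} and \eqref{FE} give $\eta_q(y)W_q(y)=\epsilon_qW_q(y)$.

(c) Modulo elements of valuation at least $d$ we may replace $\omega_q$ by $\eta_q$. Then $\hat\Psi_{q,s}=\Psi_{q,s}$. By \eqref{Wrule} and \eqref{FE}, $\eta_q(y)W(g\Psi_{q,s},y)=\eta_q(\det g)W(g\Psi_{q,s},y)$.
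\end{proof}

\subsection{CM values}\label{CM}
For an algebraic-valued Schwartz function $\Phi$ on $\A_f^2$ of integral zero, consider the holomorphic Eisenstein series
\[
\mathbf E_\Phi(\tau)=\frac{\Gamma(k)}{2(-2\pi i)^k}\sum_{(m,n)\in\Q^2\setminus0}\frac{\Phi(m,n)}{(m\tau+n)^k|m\tau+n|^{2s}}\Big|_{s=0}.
\]
With $\partial$ the Maass--Shimura operator, put
\begin{equation}\label{e}
e(\Phi)=\Big(\frac{-2\pi i}{\Omega_K}\Big)^{k+2\kappa}\partial^\kappa\mathbf E_\Phi(\ov\theta)
=\frac{\Gamma(k+\kappa)}{2\Omega_K^{k+2\kappa}}\Big(\frac{2\pi}{\sqrt{D_K}}\Big)^\kappa\sum_{x\in K^\times}\frac{\Phi(x)}{\chi_\infty(x)\Nm(x)^s}\Big|_{s=0}.
\end{equation}
Thus $e(\alpha\Phi)=\chi_\infty(\alpha)e(\Phi)$ for $\alpha\in K^\times$. The number $e(\Phi)$ is a linear combination of Eisenstein--Kronecker numbers at torsion points of $E$. These are algebraic and Galois equivariant in the curve, the differential and the point (cf.~\cite[II.3]{dS}). So if $\sigma$ fixes $K$ and a field of definition of $(E,\omega_E)$, there is $t_\sigma\in\wh O_K^\times$ with
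\begin{equation}\label{Gal}
e(\Phi)^\sigma=e(t_\sigma\Phi^\sigma)\qquad\text{for all }\Phi.
\end{equation}

Call $\phi=\bigotimes_{q\ne\ell}\phi_q$ \emph{admissible} if $\phi_q\in\mathcal S_q$, if $\phi_q=1_{O_q}$ for almost all $q$, and if $u(x)\phi=\zeta\phi$ for some $x\in\A'$ and $\zeta\neq1$. Then $\zeta$ has finite order prime to $\ell$, and $\tilde\phi(m,m')=0$ when $mm'=0$. For $\Phi=\phi_\ell\otimes\phi$ with $\phi_\ell\in\mathcal S_\ell$, Poisson summation gives
\begin{equation}\label{qexp}
\mathbf E_\Phi=\sum_{m,m'\in\Q_{>0}}\tilde\Phi(m,m')\,m'^{\,k-1}e^{2\pi imm'\tau}=\sum_{\beta\in\Q_{>0}}\beta^{k-1}W(\phi_\ell,\beta)W(\phi,\beta)e^{2\pi i\beta\tau},
\end{equation}
where $W(\phi,y)=\prod_{q\neq\ell} W(\phi_q,y_q)$. For $g\in G$ and a sign $\ve$, put
\[
F_\phi(g)=|\det g|^{-\kappa}e(\Phi_\ell^\flat\otimes g\phi),\qquad m^\ve(\phi)=\inf_{g\in G^\ve}v(F_\phi(g)),\qquad w^\ve(\phi)=\inf_{\eta(y)=\ve}v(W(\phi,y)).
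\]
As in Lemma~\ref{sign}(a), we have $w^{-\ve}(\phi)\le w^\ve(\phi)+d$. A \emph{level} of $\phi$ is a multiple $N$ of $12\ell D_K$ whose principal congruence subgroup fixes $\Phi_\ell^\flat\otimes\phi$.

Let $\CW$ be the ring of integers of a sufficiently large finite extension of the completion of $\Q_\ell^{\rm ur}$, with maximal ideal $\mathfrak m$ and residue field $\F$. Identify $K$ with $H_1(E(\C),\Q)$ by sending $x$ to the period $\Omega_K\ov x$. For $g\in G$, the lattice $\wh\Z^2g^{-1}$ defines a curve $E_g$ over $\CW$ with a prime-to-$\ell$ quasi-isogeny to $E$. Let $\bx(g)$ denote $E_g$ together with the level structure $x\mapsto xg^{-1}$, the differential $\omega_E$ and the $K$-stable splitting of the Hodge filtration.

We use the following facts from Katz's theory \cite{Ka1}, \cite[Ch.~II]{Ka2}.
\begin{itemize}
\item The Eisenstein sum for $\Phi_\ell^\flat\otimes\phi$ defines an algebraic modular form $f$ of weight $k$ on the disconnected modular curve of level $N$, with $F_\phi(g)=\partial^\kappa f(\bx(g))$. On the component containing the $\bx(g)$ with $\det g=y$, a $q$-expansion of $f$ is \eqref{qexp} for $a(y)\phi$.
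\item If $\ell$ splits, then $E[\mathfrak l^\infty]$ is the connected part of $E[\ell^\infty]$. After the change of basis $h_\ell$, the form $f$ has level $\Gamma_1(\ell^n)$ at $\ell$, where $\ell^n\parallel N$, and so it is a function on the Igusa tower. Up to a unit independent of $g$, we have $\partial^\kappa f(\bx(g))=\Theta^\kappa f(\bx(g))$. Here $\Theta$ multiplies the $\beta$-th Fourier coefficient by $\beta$.
\end{itemize}

If $\ell$ is non-split, let $B$ be the opposite of the endomorphism algebra of $E_\F$. It is the quaternion algebra ramified at $\ell$ and $\infty$, and $K^\times\subset B^\times\subset G$. Let $O_B$ be the maximal order given by the endomorphisms. Put $\Lambda_0=B^\times\cap O_{B,\ell}^\times$, and $\Lambda_M=B^\times\cap(1+\ell^MO_{B,\ell})$ for $M\geq1$.

\subsection{The least valuation}
When $m^\ve(\phi)$ is finite, divide $F_\phi$ by an element of that valuation and reduce modulo $\mathfrak m$. This gives a non-zero function $\ov F:G^\ve\to\F$.

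\begin{prop}\label{good}
Let $\ell$ be good and let $\phi$ be admissible of level $N$. Then $m^\ve(\phi)=w^\ve(\phi)$ if $\ell\nmid D_K$, and $m^\ve(\phi)=\min_\pm w^\pm(\phi)$ if $\ell\mid D_K$. If this number is finite, the following holds.
\begin{itemize}
\item[(a)] For $\ell$ split, $\ov F(g)=\ov f(\bx(g))$ for a regular function $\ov f$ on a union of components of the ordinary Igusa curve of level $N$ over $\F$. On each component, $\ov f$ is either zero or non-constant of degree $N^{O(1)}$.
\item[(b)] For $\ell$ non-split, $\ov F$ is left invariant under $\Lambda_3$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\phi_\ell=h_\ell\Phi_\ell$ if $\ell$ splits, and $\phi_\ell=1_{O_\ell}$ otherwise. Then $\tilde\phi_\ell$ is integral, is supported on $\Z_\ell^2$, and is a unit on $(\Z_\ell^\times)^2$. Since $v(\omega_\ell(\ell))=1-k$, the factor $b(\beta)=\beta^{k-1}W(\phi_\ell,\beta)$ is integral, and $b(1)$ is a unit. Up to units, the Fourier coefficients for $a(y)\phi$ are $b(\beta)W(\phi,\beta y)$.

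Suppose first that $\ell\nmid D_K$. Then $\eta(\beta y)=\eta(y)$ unless $\ell$ is inert and $v(\beta)$ is odd. In that case we claim $v(b(\beta))\ge d$. For $k=1$, the number $b(\beta)$ is divisible by $1+\omega_\ell(\ell)$, which has valuation at least $d$ by the product formula. For $1<k<\ell$ we have $d=0$, because $\omega\eta$ takes the value $x^{1-k}$ at a positive integer $x$ prime to $\ell$, viewed in $\A'^\times$.

Hence the least valuation of a coefficient on the components of sign $\ve$ is $w^\ve(\phi)$, and it is attained with $\beta=1$. If it is infinite, there is nothing more to prove. Otherwise rescale $f$ so that it is zero. By the $q$-expansion principle, $f$ is integral on these components.

\emph{Split case.} The reduction $\ov f$ of $\Theta^\kappa f$ is non-zero on some component, and its $q$-expansions have no constant term. Each component is irreducible by Igusa's theorem and contains infinitely many of the points $\bx(g)$. This gives $m^\ve(\phi)=w^\ve(\phi)$, and it remains to bound the degree.

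Let $\mathbf E_0\equiv1$ be the level one Eisenstein series of weight $k_0=12(\ell-1)$. For $c\in\CW$, the zeros of $f^{k_0}-c$ modulo $\mathfrak m$ on a component where $f\not\equiv0$ lift, with multiplicity, to zeros of the classical form $f^{k_0}-c\,\mathbf E_0^k$. There are $N^{O(1)}$ of these, so $f$ modulo $\mathfrak m$ has degree $N^{O(1)}$. The component is separable of degree $N^{O(1)}$ over the $\jj$-line. Also $\Theta=\Theta(\jj)\,d/d\jj$, where $\Theta(\jj)$ is a fixed algebraic function. The bound for $\ov f$ follows.

\emph{Inert case.} The Gauss--Manin connection and the CM splitting are integral, so $F_\phi$ is integral on $G^\ve$. Its reduction depends only on the reduction of $\bx(g)$. An element of $\Lambda_1$ acts trivially on $H^1_{\rm dR}(E_\F)$, which proves (b).

Take a component on which $f\not\equiv0$. The Hasse invariant has simple zeros. If $f$ vanished at all supersingular points of this component, its quotient by the Hasse invariant would be a non-zero form of weight $k-\ell+1\le0$ vanishing at a cusp. This is impossible. Every supersingular point is the reduction of some $\bx(g)$, so $f(\bx(g))$ is a unit for some $g\in G^\ve$.

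Now vary the splitting at this point of the special fibre. The value of $\partial^\kappa f$ is a polynomial in the splitting parameter, with top term of degree $\kappa$. Its top coefficient is a unit times $k(k+1)\cdots(k+\kappa-1)f(\bx(g))$, which is non-zero as $k+\kappa<\ell$. Elements $b\in B$ of norm one that are $1$ modulo the radical of $O_{B,\ell}$ fix $\omega_E$ modulo $\mathfrak m$. They represent $\ell^2$ classes in $O_B/\ell$, which acts faithfully on $H^1_{\rm dR}(E_\F)$. So they move the splitting to $\ell^2>\kappa$ positions, and some $F_\phi(bg)$ is a unit.

\emph{Ramified case.} Let $F_0$ be defined like $F_\phi$, with $1_{O_\ell}$ in place of $\Phi_\ell^\flat$. The argument above, applied to all components, gives $\inf_Gv(F_0)=\min_\pm w^\pm(\phi)$. We may assume this is finite, and rescale so that it is zero. For $b\in\Lambda_0$ we have $F_0(bg)\equiv\iota(b)F_0(g)$, where $\iota$ is a character factoring faithfully through the residue group $\F_{\ell^2}^\times$ of $O_{B,\ell}$. Since $\eta(\det b)$ takes both signs, $F_0(g)$ is a unit for some $g\in G^\ve$.

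Take $\varpi_\ell=\alpha\in K$, and let $\alpha'$ be its image in $\T$. Then
\[
F_\phi(g)=F_0(g)+\chi(\alpha')^{-1}F_0(\alpha'^{-1}g).
\]
As $\alpha$ is a uniformiser of $B_\ell$, replacing $g$ by $bg$ multiplies the two terms by $\iota(b)$ and $\iota(b)^\ell$ modulo $\mathfrak m$. This proves (b). Choose $b$ of norm one with $\iota(b)$ of order $\ell+1$. Then $\iota(b)\ne\iota(b)^\ell$, so one of $F_\phi(g)$ and $F_\phi(bg)$ is a unit.
\end{proof}

\begin{prop}\label{bad}
Let $\ell$ be non-split. There are $\tau^\pm\in\Q\cup\{\infty\}$, not both infinite and depending only on $\lambda_\infty,\lambda_\ell,\omega$, such that every admissible $\phi$ satisfies
\[
m^\ve(\phi)=\min\big(\tau^++w^\ve(\phi),\ \tau^-+w^{-\ve}(\phi)\big).
\]
When this is finite, $\ov F$ is left invariant under some $\Lambda_M$. If $\lambda$ is self-dual, then $\tau^{-\epsilon_\ell}=\infty$.
\end{prop}
\begin{proof}
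\emph{Continuity.} Consider the affine $\CW$-scheme of elliptic curves with a Drinfeld basis of level $N$ and a basis of $H^1_{\rm dR}$ adapted to the Hodge filtration. Fix such a de Rham basis for $E$ and transport it to each $E_g$. Then $F_\phi$ is the restriction to these $\CW$-points of a regular function on the generic fibre. So $m^\ve(\phi)>-\infty$.

Given $n$, Drinfeld's rigidity lemma \cite[\S1.1]{Ka3} shows that $\ell^MO_B$ lifts to endomorphisms of $E$ modulo $\ell^n$ for large $M$. After increasing $M$, each $b\in\Lambda_M$ lifts and acts trivially on the de Rham cohomology and on the level structure at $\ell$. The points attached to $bg$ and $g$ then agree modulo $\ell^n$. This gives the invariance of $\ov F$.

\emph{Reduction to one function.} For $q\neq\ell$ and $y\in\Q_q^\times$, let $\Pi_y$ be the average of $\psi(xy)u(x)$ over $x\in y^{-1}q^{-s}\Z_q$. It multiplies $W(\phi_q,\cdot)$ by the indicator function of $y(1+q^s\Z_q)$. We claim that $m^\ve(\phi)=\inf_ym^\ve(\Pi_y\phi)$.

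The inequality $\le$ is clear. If it were strict, every $\Pi_y$ would kill $\ov F$. By Fourier inversion, $\ov F$ would be right invariant under $u(\Q_q)$. Being smooth, it would be invariant under $\SL_2(\Q_q)$, and hence under $G^1$ by strong approximation. This contradicts $u(x)\phi=\zeta\phi$, and proves the claim.

Let $R\not\ni\ell$ be a non-empty finite set of primes containing all $q\ne\ell$ at which $\omega$ or $\eta$ ramifies. Put $\Psi_{R,s}=\bigotimes_{q\in R}\Psi_{q,s}\otimes\bigotimes_{q\notin R\cup\{\ell\}}1_{O_q}$ and $\tau^\ve_{R,s}=m^\ve(\Psi_{R,s})$. By \eqref{qexp}, $F_\phi$ is determined by $W(\phi,\cdot)$. Apply the claim at each $q\in R$, and use \eqref{Wrule} and \eqref{Psi}. If $\phi_q=1_{O_q}$ outside $R$ and $s$ is large, we obtain
\begin{equation}\label{Ih}
m^\ve(\phi)=\inf\Big\{v(W(\phi,y))+\tau_{R,s}^{\ve\eta(y)}:\ y\in\prod_{q\in R}\Q_q^\times\Big\}.
\end{equation}
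Taking $\phi=\Psi_{R,s'}$ shows that $\tau^\ve_R=\tau_{R,s}^\ve$ is independent of $s$. Now apply \eqref{Ih} for $R'=R\cup\{q\}$ to the same $\phi$. If $q$ splits, we get $\tau^\ve_R=\tau_{R'}^\ve$. If $q$ is inert, we get
\[
\tau^\ve_R=\min\big(\tau_{R'}^\ve,\ \tau_{R'}^{-\ve}+v(1+\omega_q(q))\big).
\]
Choosing $q$ with equality in Lemma~\ref{sign}(a) gives $\tau_R^{\ve}\le\tau_R^{-\ve}+d$ for every $R$. This inequality for $R'$ then gives $\tau_R^\ve=\tau_{R'}^\ve$ for every inert $q$. So $\tau^\ve=\tau^\ve_R$ is independent of $R$, and \eqref{Ih} yields the formula.

\emph{Finiteness.} Since $W_\ell\ne0$, the form $f$ attached to $\Psi_{R,s}$ is non-zero, and so is $\partial^\kappa f$. The points $\bx(g)$ are dense in the complex topology, so some $\tau^\ve$ is finite. If $\lambda$ is self-dual, a non-zero coefficient in \eqref{qexp} for $a(y)\Psi_{R,s}$ requires $\eta_\ell(\beta)=\epsilon_\ell$ and $\eta(\beta y)=1$. Hence $\eta(y)=\epsilon_\ell$.
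\end{proof}

\section{Galois averages of toric sums}\label{s3}
This section expresses the valuation of an $L$-value through a sum of bounded length.

\subsection{Setting}
Let $\Sigma\subset S$ be non-empty, and put
\[
C_\Sigma=K^\times\backslash\wh K^\times/\wh\Z^\times\textstyle\prod_{q\notin\Sigma}O_q^\times .
\]
Its torsion subgroup $\Delta$ is finite, and $C_\Sigma/\Delta=\prod_{p\in\Sigma}\Gamma_p$, where $\Gamma_p\simeq\Z_p$ is the anticyclotomic Galois group. The group $\bigoplus_{q\notin\Sigma}K_q^\times/\Q_q^\times O_q^\times$ injects into $C_\Sigma$, because $K^\times\cap\Q_p^\times=\Q^\times$. Its torsion subgroup $\Delta_0$ has as $\F_2$-basis the $\varpi_q$ with $q\mid D_K$ and $q\notin\Sigma$. Fix representatives $\delta_1=1,\delta_2,\dots,\delta_r\in\T$ of $\Delta/\Delta_0$.

\begin{lem}\label{dio}
Let $i\ne j$ and $D\ge2$. Let $\alpha\in O_K$ with $0<\Nm(\alpha)\le D$, and put $\xi=\alpha\delta_j/\delta_i$. Then $|\xi/\ov\xi-1|_w\ge D^{-O(1)}$ for some place $w$ above $\Sigma$.
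\end{lem}
\begin{proof}
Put $h=\#\Delta$. There is a fixed $\beta\in K^\times$ such that $(\xi/\ov\xi)^h=\alpha^h\beta/\ov{\alpha^h\beta}$ at all places above $\Sigma$. This element of $K$ has height $D^{O(1)}$. If the assertion fails for a large exponent, it equals $1$ by Liouville's inequality. Then each $(\xi/\ov\xi)_w$ is a root of unity close to $1$, so $\xi_p\in\Q_p^\times$ for all $p\in\Sigma$. This puts $\delta_j/\delta_i$ in $\Delta_0$, a contradiction.
\end{proof}

Let $M_\lambda$ be the field generated by $K$, a field of definition of $(E,\omega_E)$, the values of $\chi$ on $\wh K^\times$, and $\mathfrak g(\lambda)$. It has degree $N_\lambda^{O(1)}$. The cyclotomic character maps its decomposition group at $v$ onto the closed subgroup of $\prod_{p\in\Sigma}\Z_p^\times$ generated by $\ell^{f_0}$, for some $f_0\le[M_\lambda:\Q]$. So we may choose $s\ge5$ with $2^s\le N_\lambda^{O(1)}$ such that this subgroup contains $\mathcal U=\prod_{p\in\Sigma}(1+p^s\Z_p)$ and $\chi$ is trivial on each $1+p^sO_p$. The function
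\begin{equation}\label{phi}
\phi=\bigotimes_{p\in\Sigma}\Psi_{p,s}\otimes\bigotimes_{q\notin\Sigma\cup\{\ell\}}\Phi_q^\flat
\end{equation}
is admissible and has a level $N\le N_\lambda^{O(1)}$, which we take divisible by each $p^{s}$.

Let $\nu$ be a finite order character of $C_\Sigma/\Delta$ of conductor $\prod p^{n_p}$, with all $n_p\ge2s$. Choose $c_p\in p^{-n_p}\Z_p^\times$ such that $\nu_p(1+z\theta)=\psi(c_pz)$ for $z\in p^{n_p-s}\Z_p$. Put
\[
\gamma=\gamma(c)=\prod_{p\in\Sigma}\mat0{c_p}10\in G.
\]

\subsection{The average}
\begin{prop}\label{avg}
With the units $a_i=\chi(\delta_i)|\det\delta_i|^\kappa$, we have
\[
v(\La(\lambda\nu))=\min_{t\in\T}\,v\Big(\sum_{i=1}^ra_iF_\phi(\delta_it\gamma)\Big).
\]
\end{prop}
\begin{proof}
Let $V_p=(\Z_p+p^{n_p-s}O_p)^\times$. The image $V$ of $\prod V_p$ in $C_\Sigma$ is open and torsion-free. By the choice of $c_p$, we have $\gamma_p\Psi_{p,s}=(\chi\nu)^{-1}1_{V_p}$. Put $\Phi=\bigotimes_{p\in\Sigma}\Psi_{p,s}\otimes\bigotimes_{q\notin\Sigma}\Phi_q$. Unfolding \eqref{e} to Tate's integral gives
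\begin{equation}\label{unfold}
\La(\lambda\nu)=\sum_{t\in C_\Sigma/V}\chi\nu(t)\,e(t\gamma\Phi).
\end{equation}
The factor $\frac12$ in \eqref{e} cancels the two units $\pm1$ of the order of conductor $\prod p^{n_p-s}$.

For $a\in\mathcal U$, the character $\nu^a$ admits the same $\gamma$. Apply \eqref{Gal} to an element $\sigma$ of the decomposition group that maps to $a$. This gives $\La(\lambda\nu)^\sigma=\chi\nu^a(t_\sigma)^{-1}\La(\lambda\nu^a)$. So all the $\La(\lambda\nu^a)$ have the same valuation.

The average of $\nu^a(h)$ over $a\in\mathcal U$ is $\nu(h)$ if the order of $\nu(h)$ divides $\prod p^s$, and is zero otherwise. The first case occurs exactly for $h\in\Delta V$. Therefore the average of $\nu^a(t)^{-1}\La(\lambda\nu^a)$ is
\[
P(t)=\sum_{\delta\in\Delta}\chi(t\delta)\,e(t\delta\gamma\Phi).
\]
The average is over a finite group of order prime to $\ell$, so $v(P(t))\ge v(\La(\lambda\nu))$. Conversely, $\La(\lambda\nu)=\sum_{t\in C_\Sigma/\Delta V}\nu(t)P(t)$. Finally, $\T$ surjects onto $C_\Sigma$, and the sum over $\Delta_0$ replaces each $\Phi_q$ by $\Phi_q^\flat$. So for $t\in\T$, the number $P(t)$ is a unit multiple of $\sum a_iF_\phi(\delta_it\gamma)$.
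\end{proof}

\section{Effective independence of CM values}\label{s4}
This section proves the following result, in the notation of Section~\ref{s3}.

\begin{thm}\label{indep}
Put $\ve=\eta(\det\gamma)$. If $\ell$ is good and every $p^{n_p}$ exceeds a sufficiently large fixed power of $N$, then
\[
\min_{t\in\T}\,v\Big(\sum_ia_iF_\phi(\delta_it\gamma)\Big)=m^\ve(\phi).
\]
If $\ell$ is not good, the same holds once every $n_p$ is large in terms of $\lambda$.
\end{thm}

The inequality $\ge$ is clear. So we assume that $m^\ve(\phi)$ is finite and that
\begin{equation}\label{rel}
\sum_ia_i\ov F(\delta_it\gamma)=0\qquad\text{for all }t\in\T,
\end{equation}
and we seek a contradiction. Choose $g_0\in G^\ve$ with $\ov F(g_0)\neq0$. By class field theory and weak approximation,
\begin{equation}\label{t0}
\det g_0=\beta\det(t_0\gamma)
\end{equation}
with $t_0\in\T$ and $\beta\in\Q_{>0}$, where $\beta$ is as close to $1$ in $\Q_\ell$ as we wish.

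\subsection{Split case}
Let $\mathsf T_n$ be the correspondence on the affine space $\mathbf A^r_\F$ of $\jj$-invariants given by a cyclic isogeny of degree $n$ in each coordinate. Let $n=qq'$, for distinct primes $q,q'>\max(3,\ell)$. By Igusa \cite{Ig}, the Galois group of $\F(\jj)$ acts on the cyclic subgroups of order $n$ of the generic curve through the full group $\mathrm{PSL}_2(\F_q)\times\mathrm{PSL}_2(\F_{q'})$. A power of this group has no proper subgroup of index less than $\min(q,q')$, since it is generated by elements of orders $q$ and $q'$.

\begin{lem}\label{stable}
Let $Z\subsetneq\mathbf A_\F^r$ be closed and irreducible of degree at most $D$, with no constant coordinate. Suppose that $Z\subset\mathsf T_nZ$, where $n=qq'$ is as above and $q,q'>D$. Then for some $i\ne j$, the $i$-th and $j$-th curves at every point of $Z$ are related by an isogeny of degree at most $D$.
\end{lem}
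\begin{proof}
Suppose that the projection of $Z$ to every pair of coordinates is dominant. The Galois group of $\F(Z)$ has image of index at most $D$ in the group attached to each pair, so it surjects onto that group. By Goursat's lemma it surjects onto the product of all $2r$ simple factors. Hence it permutes the $\mathsf T_n$-neighbours of the generic point transitively. One of them lies on $Z$, so all do. They form a product of sets of size greater than $D$. But $Z$ lies in a hypersurface of degree at most $D$, a contradiction.

So some projection of $Z$ has as its closure a plane curve $Y\subset\mathsf T_nY$ of degree at most $D$. Let $(E_1,E_2)$ be its generic pair. Work over an algebraic closure of the completion of $\F(Y)$ at a pole of $\jj(E_1)$, with valuation $\operatorname{ord}$. Then $E_1$ is a Tate curve with parameter $t_1$.

The Galois group of $\F(Y)$ is transitive on the cyclic subgroups of order $n$ in $E_1$. So $E_1/\mu_n$ is the first member of another generic pair on $Y$ that is a $\mathsf T_n$-neighbour of $(E_1,E_2)$. Iterating gives generic pairs $(E_1^{(m)},E_2^{(m)})$ in which $E_1^{(m)}$ has parameter $t_1^{n^m}$. Their $\jj$-invariants generate an extension $\mathcal K_m$ of $\F((t_1^{n^m}))$ of degree at most $D$. Thus
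\begin{equation}\label{ord}
\text{the least positive value of $\operatorname{ord}$ on $\mathcal K_m$ tends to infinity.}
\end{equation}

Suppose that $E_2$ has good reduction. Isogenies of degree prime to $\ell$ identify deformation spaces, and these have degree at most $12$ over the $\jj$-line. So the difference between $\jj(E_2^{(m)})$ and its residue has positive and bounded valuation. This contradicts \eqref{ord}.

Hence $E_2$ is a Tate curve, with parameter $t_2$. Up to a root of unity, the parameter of $E_2^{(m)}$ is a power of $t_2$ with exponent in $\Z_{(\ell)}^\times$. Form the monomial with coprime exponents in the parameters of $E_1^{(m)}$ and $E_2^{(m)}$ that has valuation zero. Dividing by its residue gives a $1$-unit $u_m\in\mathcal K_m$. It is a power of $u_0$ with exponent in $\Z_{(\ell)}^\times$, so $\operatorname{ord}(u_m-1)=\operatorname{ord}(u_0-1)$. By \eqref{ord}, $u_0=1$. As $\F^\times$ is torsion, $t_1$ and $t_2$ are multiplicatively dependent, and $E_1$ is isogenous to $E_2$.

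A generator of $\operatorname{Hom}(E_1,E_2)\simeq\Z$, or its dual, is a cyclic isogeny of degree $n'$ prime to $\ell$ followed by the $\ell^a$-power Frobenius. One projection of $Y$ then has separable degree at least $n'$ and inseparable degree at least $\ell^a$. Thus $n'\ell^a\le D$. The modular equation of this degree holds on all of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep} for split $\ell$]
The lattice $\wh\Z^2\gamma^{-1}$ is the completed order $\wh O_{\mathbf c}$ of conductor $\mathbf c=\prod p^{n_p}$. Consider the map
\[
J:\operatorname{Pic}(O_{\mathbf c})\to\F^r,\qquad t\mapsto\big(\jj(E_{\delta_it\gamma})\bmod\mathfrak m\big)_i .
\]
Since $E_\F$ has endomorphism ring $O_K$, each coordinate of $J$ is injective. The \emph{density} of a subset of $\F^r$ will mean the proportion of $t$ mapped into it.

Let $Y_i$ be the Igusa component containing $\bx(\delta_it_0\gamma)$. By \eqref{t0} and Proposition~\ref{good}(a), $\ov f$ is non-constant on $Y_1$. So the equation $\sum a_i\ov f(z_i)=0$ defines a proper closed subset of $\prod Y_i$. By B\'ezout's theorem, its image in $\mathbf A^r$ lies in a proper closed set of degree $N^{O(1)}$. Each $\bx(\delta_it\gamma)$ stays on $Y_i$ as $t/t_0$ runs over a subgroup of index at most $N$. By \eqref{rel}, there is therefore an irreducible $Z\subsetneq\mathbf A^r$ of degree at most $D$ and density at least $1/D$, for an integer $D\le N^{O(1)}$.

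Take $2D$ split primes outside $\Sigma$, each larger than $\max(D,3,\ell)$ and of size $D^{O(1)}$, and a prime ideal above each. Translate $J^{-1}(Z)$ by these ideals. By Cauchy--Schwarz, two translates meet in a proportion at least $1/(2D^2)$ of the group. So $Z\cap\mathsf T_nZ$ has density at least $1/(2D^2)$, for a product $n$ of two of the primes. If $Z\not\subset\mathsf T_nZ$, then B\'ezout's theorem gives a component of smaller dimension with the properties of $Z$, with $D^{O(1)}$ in place of $D$. After at most $r$ steps we have $Z\subset\mathsf T_nZ$, still with $D\le N^{O(1)}$.

If a coordinate is constant on $Z$, then $\#\operatorname{Pic}(O_{\mathbf c})\le D$, so $\mathbf c\le N^{O(1)}$. Otherwise Lemma~\ref{stable} gives an isogeny of degree at most $D$ between the reductions of $E_{\delta_it\gamma}$ and $E_{\delta_jt\gamma}$, for some $t$ and $i\neq j$. It is given by $\alpha\in K^\times$ such that $\xi=\alpha\delta_j/\delta_i$ lies in $\wh O_{\mathbf c}$ and generates an ideal of norm at most $D$. Hence $|\xi/\ov\xi-1|_w\le Dp^{-n_p}$ for $w\mid p\in\Sigma$, where $|\cdot|_w$ extends $|\cdot|_p$. Also $\alpha$ has bounded denominator and $\Nm(\alpha)\ll D$. By Lemma~\ref{dio}, some $p^{n_p}\le N^{O(1)}$. Both cases contradict the hypothesis.
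\end{proof}

\subsection{Non-split case}
\subsubsection{Setting}
By Proposition~\ref{good} or~\ref{bad}, $\ov F$ is left invariant under some $\Lambda=\Lambda_M$ with $M\ge3$. Replace $N$ by $\ell^MN$. For good $\ell$ we have $M=3$. The argument below is the same whether or not $\ell$ is good.

By the Hasse--Schilling theorem and weak approximation, $\beta$ in \eqref{t0} is the reduced norm of an element of $\Lambda$. So $\ov F$ is non-zero on $t_0\gamma G^1$. Left translation by an element of $K^\times$ prime to $\ell$ multiplies $\ov F$ by a non-zero constant. We may therefore take $t_0$ in a fixed compact subset of $\T$. Discard the indices $i$ for which $\ov F$ vanishes on $\delta_it_0\gamma G^1$, and let $r\geq1$ be the number that remain.

Fix $p\in\Sigma$, and let $p^\sigma\parallel N$, so that $\sigma\ge5$. Let $U=U_pU^p\subset G$ be the principal congruence subgroup of level $N$. Put
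\[
X=\Lambda\backslash G/U^p,\qquad H=\SL_2(\Q_p).
\]
By strong approximation, the image $X_i$ of $\delta_it_0\gamma G^1$ in $X$ is a single $H$-orbit, with discrete cocompact stabilisers. The principal congruence subgroup of $H$ of level $p^n$ has at most $(Np^n)^{O(1)}$ orbits on $X_i$. We let $\GL_2(\Q_p)$ act diagonally on $X^r$.

Put $\CB=\prod_{q\in\Sigma}c_qN\Z_q$, with its Haar probability measure, and
\[
z(x)=(\delta_it_0\gamma u(x))_i\in\textstyle\prod_iX_i\qquad(x\in\CB).
\]
For $q\in\Sigma$ and $y\in N\Z_q$ we have
\[
\gamma_q^{-1}(1+y\theta)\gamma_q=\begin{pmatrix}1&c_qy\\-y\Nm(\theta)/c_q&1+y\operatorname{Tr}\theta\end{pmatrix}\in u\Big(\frac{c_qy}{1+y\operatorname{Tr}\theta}\Big)U_q .
\]
So \eqref{rel} implies
\begin{equation}\label{horo}
\sum_ia_i\ov F(z_i(x))=0\qquad\text{for all }x\in\CB.
\end{equation}

For a matrix $h$ over $\Q_q$, let $|h|$ be the largest absolute value of an entry. If $h$ is invertible, put
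\[
\|h\|=\frac{|h|}{|\det h|^{1/2}},\qquad \langle h\rangle=\frac{\max(|h_{21}|,|h_{11}-h_{22}|)}{|\det h|^{1/2}},\qquad Q_h(x)=h_{12}+(h_{11}-h_{22})x-h_{21}x^2 .
\]
The polynomial $Q_h(x)$ is the upper right entry of $u(-x)hu(x)$. Let $Q\neq0$ be a polynomial of degree at most two, with Gauss norm $|Q|_I$ on a ball $I\subset\Q_q$. Factoring $Q$ shows that
\begin{equation}\label{poly}
|Q(x)|\le\varrho\,|Q|_I\quad\text{for a proportion at most }2\varrho^{1/2}\text{ of }x\in I.
\end{equation}
We write $|Q|_L$ for the Gauss norm on $|x|\le L$.

\subsubsection{Non-concentration}
Let $\Omega(R,\varrho)$ be the set of $g\in G$ such that
\[
\prod_{q\notin\Sigma\cup\{\ell\}}\|g_q\|\le R,\qquad\|g_q\|\le R\ \ (q\in\Sigma),\qquad\langle g_p\rangle\le\varrho .
\]
A point of $X^r$ represented by $(g_i)$ is \emph{$(R,\varrho)$-degenerate} if $g_i^{-1}bg_j\in\Omega(R,\varrho)$ for some $i\ne j$ and $b\in B^\times$.

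\begin{lem}\label{nonc}
There is a constant $A_1$ with the following property. Let $R\geq N$, and let $c$ be any tuple with $|c_q|\ge R^{A_1}$ for all $q\in\Sigma$. Then the set of $x\in\CB$ for which $z(x)$ is $(R,R^{-A_1})$-degenerate has measure at most $4^{-r}$.
\end{lem}
\begin{proof}
Fix $i\ne j$ and a large constant $C$, and put $\varrho=R^{-A_1}$. For $b\in B^\times/\Q^\times$, put $h_b=(\delta_it_0\gamma)^{-1}b\,\delta_jt_0\gamma$. Let $J_b\subset J_b'$ be the sets of $x\in\CB$ for which $u(-x)h_bu(x)$ lies in $\Omega(R,\varrho)$ and in $\Omega(CR,C\varrho)$ respectively.

\emph{The sets $J_b'$ are disjoint.} Suppose that $J'_b$ meets $J'_{b'}$. Put $b''=b^{-1}b'$ and $\xi=4-\operatorname{Tr}(b'')^2/\det b''\in\Q$. The element $b''$ is conjugate to $g^{-1}g'$ with $g,g'\in\Omega(CR,C\varrho)$. Hence $|\xi|_p\le C\varrho(CR)^3$ and $\prod_{q\ne p,\ell}|\xi|_q\le(CR)^{O(1)}$. Since $B$ ramifies at $\ell$ and $\infty$, we also have $|\xi|_\ell\le1$ and $0\le\xi\le4$. For large $A_1$ the product formula forces $\xi=0$, so $b''\in\Q^\times$.

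\emph{No $J_b'$ is all of $\CB$.} Suppose otherwise. At $q\in\Sigma$, scale $h=h_{b,q}$ so that $1\le|\det h|\le q$. Then $Q_h$ is $O(R)$ on $c_qN\Z_q$. So $|h_{12}|$, $|c_q(h_{11}-h_{22})|$ and $|c_q^2h_{21}|$ are $O(R^3)$. Thus
\[
\gamma_qh\gamma_q^{-1}=\mat{h_{22}}{c_qh_{21}}{h_{12}/c_q}{h_{11}}
\]
is within $O(R^{3-A_1})$ of a scalar. The same holds, after scaling, for $(\delta_i^{-1}b\delta_j)_q$. In particular $\prod_{q\ne\ell}\|b\|_q\ll R$, so we may take $b\in O_B$ with $\det b\ll R^2$. The reduced norm of $b\theta-\theta b$ is then an integer of size $O(R^2)$ and of $p$-adic absolute value $O(R^{3-A_1})$. So it is zero, and $b\in O_K$. For large $A_1$ this contradicts Lemma~\ref{dio}.

Suppose now that $J_b\neq\emptyset$. Both $J_b$ and $J_b'$ are products over $q\in\Sigma$. Their factors at $q$ have the form $\{P\le1\}$ and $\{P\le C\}$, where $P$ is a maximum of finitely many weighted absolute values of polynomials of degree at most two. Some factor of $J_b'$ is a proper subset of $c_qN\Z_q$. Decompose it into maximal balls. The next larger ball around each contains a point with $P>C$. Applying \eqref{poly} to these larger balls gives $\operatorname{meas}J_b\le2qC^{-1/2}\operatorname{meas}J_b'$. Sum over $b$ and over $i,j$, and take $C$ large.
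\end{proof}

\subsubsection{A closing lemma}
\begin{lem}\label{close}
There is a constant $A_0\ge1$ with the following property. Let $R\ge2$ and $\varrho<R^{-A_0}$, and let $g_1,g_2\in G$ have images $y_1,y_2\in X$. Suppose that more than $A_0\log R$ elements $h\in H$ with $|h|\le R$ satisfy
\[
y_1h=y_1,\qquad y_2h=y_2w_h\quad\text{for some }w_h\in H\text{ with }|w_h-1|\le\varrho .
\]
Then there is $b\in B^\times$ such that $g=g_1^{-1}bg_2$ has $\prod_{q\neq p,\ell}\|g_q\|\le R^{A_0}$, and a scalar multiple of $g_p$ is within $R^{A_0}\varrho$ of $1$.
\end{lem}
\begin{proof}
For each $h$ there are $\beta_h,\beta'_h\in B$ of norm one with $g_1^{-1}\beta_hg_1\in hU^p$ and $g_2^{-1}\beta_h'g_2\in hw_h^{-1}U^p$. This statement and the conclusion are preserved when $g_1,g_2$ are multiplied on the left by elements of $B^\times$. So we may assume that they lie in a fixed compact set. Then $\beta_h$ and $\beta_h'$ have height $O(R)$ in a fixed basis of $B$.

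The $\beta_h$ are distinct, have norm one and are integral away from $p$. A quadratic subfield therefore contains $O(\log R)$ of them. So two of them, $\beta_{h_1}$ and $\beta_{h_2}$, do not commute. Consider the $\Q$-linear map
\[
B\to B^2,\qquad b\mapsto(\beta_{h_1}b-b\beta'_{h_1},\ \beta_{h_2}b-b\beta'_{h_2}),
\]
whose matrix has height $R^{O(1)}$. Its kernel has dimension at most one, since a ratio of non-zero solutions commutes with both $\beta_{h_i}$. It sends $g_{1,p}g_{2,p}^{-1}\in B_p$ to an element of size $O(R\varrho)$. By Cramer's rule, $g_{1,p}g_{2,p}^{-1}$ is within $R^{O(1)}\varrho$ of the $\Q_p$-span of the kernel. For large $A_0$ the kernel is therefore non-zero. It is spanned by some $b\in O_B$ of height $R^{O(1)}$, which has the required properties.
\end{proof}

\subsubsection{Shortening a relation}
\begin{proof}[Proof of Theorem \ref{indep} for non-split $\ell$]
Below, the parameters $L$, $L'$, $L_t$ and $R$ are non-negative powers of $p$. Put
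\[
H_L=\{h\in H:\ h_{11},h_{22}\in1+p^\sigma\Z_p,\ |h_{12}|\le L,\ |h_{21}|\le p^{-\sigma}/L\}.
\]
This is the group $\alpha_LH_1\alpha_L^{-1}$, where $\alpha_L=a(L^{-1})\in\GL_2(\Q_p)$. Let $H_L^-$ be its lower triangular subgroup. Then $H_L=\{u(x):|x|\le L\}\,H_L^-$ and $H_L^-\subset U_p$. Also $H^-_{L'}\subset H_L$ whenever $L\le L'$.

We shall choose $N\le L_1\le\dots\le L_r\le N^{O(1)}$. Let $\CE_t$ be the set of $y\in\prod X_i$ for which the functions $h\mapsto\ov F(y_ih)$ on $H_{L_t}$ satisfy a non-trivial linear relation with at most $t$ terms. It is stable under $H_{L_t}$. For $\CE\subset\prod X_i$, write $[\CE]$ for the measure of $\{x\in\CB:z(x)\in\CE\}$. We shall prove that
\begin{equation}\label{ind}
\CE_1=\emptyset,\qquad[\CE_t]\le4[\CE_{t-1}]+4^{-r}\quad(2\le t\le r).
\end{equation}
This gives $[\CE_r]<1$. But \eqref{horo} gives $[\CE_r]=1$, because $|c_pN|\ge L_r$ by hypothesis. So \eqref{ind} completes the proof.

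\emph{Step 1: one term.} By the Jacquet--Langlands correspondence and the Ramanujan bound in weight two, $H$ acts on the functions of mean zero in $L^2(X_i)$ by a tempered representation. Let $L$ be an even power of $p$, and let $\alpha\in H$ be a scalar multiple of $\alpha_L$. For $y,y'\in X_i$, the sets $y\alpha H_1$ and $y'(U_p\cap H)$ are stable under $U_p\cap H$ and have probability measure at least $N^{-O(1)}$. By the bound for tempered matrix coefficients \cite{CHH}, the measure of $y\alpha H_1\alpha^{-1}\cap y'(U_p\cap H)$ differs from the product of their measures by at most $N^{O(1)}L^{-1/4}$. So for a suitable $L_1\le N^{O(1)}$, each $H_{L_1}$-orbit in $X_i$ meets each $(U_p\cap H)$-orbit. Since $\ov F\ne0$ on $X_i$, we get $\CE_1=\emptyset$.

\emph{Step 2: the parameters.} Let $t\ge2$. Take $R=L_{t-1}^{A_2}$, $L'=R^{A_3}$ and $L_t=RL'$, where $A_2$ and $A_3$ are large constants. Let $\CE^*$ be the set of $y$ such that, for some $L$ with $L_{t-1}\le L\le L'$, at least half of the $h\in H_L$ have $yh\in\CE_{t-1}$. Equivalently, $yu(x)\in\CE_{t-1}$ for at least half of the $x$ with $|x|\le L$. The set $\CE^*$ is stable under $H_{L'}^-$. Since two $p$-adic balls are nested or disjoint, $[\CE^*]\le2[\CE_{t-1}]$.

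Divide $\CB$ into balls of radius $L_t$ in the $p$-coordinate. Those that are at least half covered by $\CE^*$ have total measure at most $4[\CE_{t-1}]$. Let $z\in\CE_t$ lie on one of the other balls. We claim that
\begin{equation}\label{claim}
z\alpha_{L'}\text{ is }(R^{A_0},R^{-A_0A_1})\text{-degenerate}.
\end{equation}
Up to a scalar, $x\mapsto z(x)\alpha_{L'}$ is a reparametrisation of the family obtained by replacing $c_p$ with $c_pL'$. So Lemma~\ref{nonc} applies to it, and \eqref{claim} implies \eqref{ind}.

\emph{Step 3: many returns.} Renumber so that the relation on $zH_{L_t}$ is
\begin{equation}\label{short}
\sum_{i\le t'}b_i\ov F(z_ih)=0,\qquad b_i\in\F^\times,
\end{equation}
where $2\le t'\le t$ by Step 1. Let $\mathcal H$ be the set of $u(x)h^-$ with $|x|\le L_t$, $zu(x)\notin\CE^*$ and $h^-\in H_{L'}^-$. Its Haar measure is at least $R/2$ times that of $H_1$. For $h\in\mathcal H$ we have $zh\notin\CE^*$, and the relation \eqref{short} holds on $zhH_{L'}$.

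Comparing volumes, some fibre of the map $\mathcal H\to X_1$, $h\mapsto z_1h$, has at least $RN^{-O(1)}$ elements. Let
\[
H'=\{g\in H:|g-1|\le(p^{\sigma+5}L_{t-1})^{-2}\}.
\]
It has $L_{t-1}^{O(1)}$ orbits on each $X_i$. For large $A_2$, the fibre therefore has a subset of at least $R^{1/2}>A_0\log R$ elements $h$ on which every orbit $z_ihH'$ is constant. Fix one of them, $h_0$, and put $y=zh_0\notin\CE^*$. Each element $h=h_0h'$ of the subset satisfies
\[
y_ih'=y_ig_i,\qquad g_1=1,\quad g_i\in H'.
\]

\emph{Step 4: divergence shortens the relation.} Suppose that, for some such $h'$, we have $\max_{i\le t'}|Q_{g_i}|_{L'}>p^5$. Let $L<L'$ be maximal with $\max_{i\le t'}|Q_{g_i}|_L\le p^5$. Then $L\ge p^5L_{t-1}$, and $|Q_{g_i}|_L\ge p^4$ for some $i\leq t'$.

Let $g=g_i$ with $i\le t'$, and let $|x|\le L$. Then $|g_{21}x|^2\le p^5|g_{21}|\le p^{-2\sigma}$, so
\[
g\,u(x)\in u\Big(x+\frac{Q_g(x)}{g_{21}x+g_{22}}\Big)U_p .
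\]
By \eqref{Psi}, this gives $\ov F(y_ig_iu(x))=\psi(-Q_{g_i}(x))\,\ov F(y_iu(x))$. Subtracting the relations at $yh'u(x)$ and $yu(x)$, we find
\[
\sum_{2\le i\le t'}b_i\big(\psi(-Q_{g_i}(x))-1\big)\ov F(y_iu(x))=0\qquad(|x|\le L).
\]
The coefficients are constant on balls of radius $p^{-5}L\ge L_{t-1}$. By \eqref{poly}, and since $p\ne\ell$, they all vanish for a proportion at most $2p^{-2}\le\frac12$ of the $x$. Hence $y\in\CE^*$, a contradiction.

\emph{Step 5: closing.} Thus $|Q_{g_2}|_{L'}\le p^5$ for every $h'$. Since $g_2\in H'$, it follows that $|\alpha_{L'}^{-1}g_2\alpha_{L'}-1|\le p^6/L'$. Also $\alpha_{L'}^{-1}h'\alpha_{L'}$ and $\alpha_{L'}^{-1}h_0\alpha_{L'}$ have entries of absolute value at most $R$. Apply Lemma~\ref{close} to $y_1\alpha_{L'}$ and $y_2\alpha_{L'}$ with $\varrho=p^6/L'$, and conjugate its conclusion by $\alpha_{L'}^{-1}h_0\alpha_{L'}$. We find that $z\alpha_{L'}$ is $(R^{A_0},p^6R^{A_0+2}/L')$-degenerate. For large $A_3$ this proves \eqref{claim}.
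\end{proof}

\section{Non-vanishing of Hecke $L$-values modulo $\ell$}\label{s5}
We now combine the preceding results, and then show that a power bound is necessary.

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmC}]
First let $\nu$ be a character of $\prod_{p\in\Sigma}\Gamma_p$ whose conductors $p^{n_p}$ are all large enough for Theorem~\ref{indep}. For good $\ell$ this means $p^{n_p}\ge N_\lambda^{O(1)}$. With $\phi$ as in \eqref{phi} and $\ve=\eta(\det\gamma)$, Proposition~\ref{avg} and Theorem~\ref{indep} give
\[
v(\La(\lambda\nu))=m^\ve(\phi)=m^\ve(h\phi).
\]
Here $h\in G^1$ is the product of the $h_q$ over the split primes $q\notin\Sigma\cup\{\ell\}$. The character $\nu$ is trivial on $K_q^\times$ for every non-split $q\notin\Sigma$, since this group has finite image in $C_\Sigma$. By Propositions~\ref{good} and~\ref{bad}, the formulas for this $\nu$ will follow from
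\begin{equation}\label{match}
w^{\pm\ve}(h\phi)=\mu_\ell^\pm(\lambda\nu).
\end{equation}

By Lemma~\ref{loc} and \eqref{Psi}, the left side is the infimum of $\sum v(W_q(y_q))$ subject to $\prod\eta_q(y_q)=\pm\ve$, where $q$ runs over the non-split primes outside $\Sigma\cup\{\ell\}$. The right side also involves the functions $W_p$ for $\lambda\nu$ at the non-split $p\in\Sigma$. As $\lambda\nu$ is wildly ramified at $p$, each of them takes a unit value. If $d=0$, the signs do not affect either side, and \eqref{match} follows.

Suppose that $d>0$. The function $\Phi_p^\flat$ for $\lambda\nu$ is an integral combination of the $t\gamma_p\Psi_{p,s}$ with $t\in K_p^\times$. By Lemma~\ref{sign}(c), $v(W_p(y))\ge d$ unless $\eta_p(y)=\eta_p(\det\gamma_p)$. So the unit values occur at this sign. The other sign cannot lower the infimum, because $w^\mp\le w^\pm+d$. This proves \eqref{match}.

Now let $\nu\in\Xi_S$ be arbitrary. Fix a splitting of $C_S$ as its torsion subgroup times $\prod_{p\in S}\Gamma_p$. Write $\nu=\nu_0\nu_1\cdots\nu_n$ accordingly, where $\nu_0$ is the torsion part and $\nu_1,\dots,\nu_n$ are ordered by increasing conductor. Put $\lambda_i=\lambda\nu_0\cdots\nu_{i-1}$. Suppose that, for some $i\ge1$, the conductor of $\nu_i$ exceeds the bounds of the first paragraph for $\lambda_i$ and all $\Sigma\subset S$. Then the case already treated applies to $\lambda_i$ and $\nu_i\cdots\nu_n$. If there is no such $i$, induction on $i$ bounds the conductor of $\nu$ in terms of $\lambda$. For good $\ell$ the resulting bound is $N_\lambda^{O(1)}$.

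It remains to evaluate the right sides. The assertions for $d<\infty$, and the two-sided bound, follow from Lemma~\ref{sign}(a). Let $\lambda\nu$ be self-dual with root number $+1$, and let $\epsilon_q$ be its local signs. By Lemma~\ref{sign}(b), $\mu_\ell^{-\epsilon_\ell}(\lambda\nu)=\infty$, so $\mu_\ell^{\epsilon_\ell}(\lambda\nu)=\mu_\ell(\lambda\nu)$. If $\ell$ is good, then $\epsilon_\ell=1$, and this gives Theorem~\ref{thmA}. For Theorem~\ref{thmC} we use also that $\tau^{-\epsilon_\ell}=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
We may assume $S\neq\emptyset$. Put $m=\cond(\rho|_{\A^\times})\prod_{p\in S}p$. The order $\Z+mO_K$ has no units other than $\pm1$. So an element of $\wh\Z^\times$ that is trivial in the ray class group modulo $m$ is congruent to $\pm1$ modulo $m$, and is killed by $\rho$. Hence $\rho|_{\A^\times}$ extends to a ray class character $\rho_0$ modulo $m$. Apply Theorem~\ref{thmA} to $\lambda\rho_0$ and $\nu=\rho/\rho_0\in\Xi_S$.
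\end{proof}

\subsection{Optimality}
\begin{prop}\label{sharp}
Let $\lambda_0$ be as in \eqref{type}, not residually self-dual, with $\ell$ good and $\mu_\ell(\lambda_0)=0$. Let $p\nmid\ell\,\Nm(\cond\lambda_0)$. There is $a>0$ with the following property. For each finite order character $\nu$ of $\Gamma_p$ of sufficiently large conductor, there is a finite order twist $\lambda$ of $\lambda_0$, with $\ell$ good, such that
\[
\Nm(\cond\nu)\ge N_\lambda^a\qquad\text{and}\qquad v(\La(\lambda\nu))>0=\mu_\ell^*(\lambda\nu).
\]
\end{prop}
\begin{proof}
Let $\nu$ have conductor $p^n$. By Linnik's theorem for ray classes \cite{We}, there is a split prime $\mathfrak q=(\pi)$ with $\pi\equiv1$ modulo $12\ell p^n\cond\lambda_0$ whose norm is bounded by a fixed power of $p^n$. Then $\chi_0\nu(\mathfrak q)\equiv1\pmod{\mathfrak m}$, where $\chi_0=\lambda_0|\cdot|_{\A_K}$. Since $\Nm\mathfrak q\equiv1\pmod{12\ell}$, there is a Hecke character $\xi$ of $\ell$-power order and conductor $\mathfrak q$. Put $\lambda=\lambda_0\xi$. It is congruent to $\lambda_0$, so $\mu_\ell^*(\lambda\nu)=0$.

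The formula \eqref{unfold} uses no Galois condition, so it holds for $\lambda$ with $s=5$. Apply it also to $\lambda_0$, with $1_{O_{\mathfrak q}^\times}$ in place of $\Phi_{\mathfrak q}$. This removes the Euler factor at $\mathfrak q$. The two test functions agree away from $\mathfrak q$ and are congruent at $\mathfrak q$. By the first expression in \eqref{qexp} and the $q$-expansion principle, used as in Proposition~\ref{good}, the corresponding CM values are integral and congruent. Hence $\La(\lambda_0\nu)$ is integral and
\[
\La(\lambda\nu)\equiv(1-\chi_0\nu(\mathfrak q))\,\La(\lambda_0\nu)\equiv0\pmod{\mathfrak m}.\qedhere
\]
\end{proof}

\end{document}
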